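# Excitation Spectrum of the Mean-Field Electron Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the electron gas on the three-dimensional torus in the mean-field regime, with Fermi momentum $k\to\infty$, we prove that the eigenvalues at a bounded distance from the ground state energy are in one-to-one correspondence with those of the free gas. Up to $O(k^{-1-\delta})$ they are the eigenvalues of a Landau Hamiltonian, with $GW$ quasiparticle energies and a statically screened interaction. The coupling constant need not be small.

## 1. Introduction

The article [Iv] refines [ILS] and finds the density of a heavy atom near a nucleus by combining two ideas. One is to perturb the Hamiltonian by a one-particle test operator, and to compare a lower bound for the perturbed energy with an upper bound for the original one. The other is that degenerate levels survive as clusters under a perturbation much larger than their gaps, provided it is small between spectral projectors. We study the excited states of an interacting Fermi gas, where a perturbed lower bound and eigenvalue clusters also appear.

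For the mean-field Fermi gas the ground state energy is known through the correlation term [BNPSS, BPSS, CHN1, CHN3]. Much less is known about excited states, in contrast with bosons [Se]. Landau's theory [La] predicts that the low levels are labelled like those of the free gas and are described by weakly interacting quasiparticles. Our purpose is to prove this and to compute the quasiparticle energies and interaction.

The Hamiltonian is
$$H_n=-\sum_{j\le n}\Delta_{x_j}+\frac1k\sum_{i<j\le n}V(x_i-x_j)\quad\text{on }\bigwedge^nL^2(\mathbb R^3/2\pi\mathbb Z^3),\tag{1.1}$$
where $V(x)=\sum_{l\ne0}\hat V(l)e^{il\cdot x}$ and, with some $g\ge0$,
$$0\le\hat V(l)=\hat V(-l)=g|l|^{-2}+O(|l|^{-3}).\tag{1.2}$$
This includes the Coulomb potential. Put $v_l=\hat V(l)/k$ and $v_0=0$.

Let $k^2\in\mathbb N$, $B=\{p\in\mathbb Z^3:|p|\le k\}$, $N=|B|$, and
$$\xi_p=|p|^2-k^2-\tfrac12,\qquad d_p=|\xi_p|,\qquad\sigma_p=\operatorname{sign}\xi_p,\qquad\mu=k^2+\tfrac12-2\pi g.$$
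Let $a_p$ annihilate the plane wave with momentum $p$. Put $c_p=a_p$ for $p\notin B$, $c_p=a_p^*$ for $p\in B$, and $n_p=c_p^*c_p$. All $c_p$ annihilate the Fermi sea $\Omega$. Colons denote normal ordering with respect to the $c_p$.

The excitations of the free gas are described by $H^0=\sum d_pn_p$. Let $\pi_m$, $m\in\frac12\mathbb Z_+$, be its spectral projectors. Further, let
$$\rho_l=\sum_pa^*_{p-l}a_p,\qquad L_l=(B+l)\setminus B,\qquad\lambda_{l,p}=|p|^2-|p-l|^2.$$
The dielectric function and the $GW$ self-energy at the Fermi level [QF, He] are
$$\epsilon_l(t)=1+2v_l\sum_{p\in L_l}\frac{\lambda_{l,p}}{\lambda_{l,p}^2+t^2},$$
$$\Sigma(q)=-\sum_{p\in B}v_{q-p}+\frac1\pi\sum_{p}v_{q-p}\int_0^\infty\frac{\xi_p}{\xi_p^2+t^2}\Big(\frac1{\epsilon_{q-p}(t)}-1\Big)dt.\tag{1.3}$$
The *Landau Hamiltonian* is the following operator on $\operatorname{Ran}\pi_m$:
$$\mathsf H_m=\pi_m\Big(\sum_q\sigma_q\big(|q|^2+\Sigma(q)-\mu\big)n_q+\frac12\sum_l\frac{v_l}{\epsilon_l(0)}:\!\rho_{-l}\rho_l\!:\Big)\pi_m.\tag{1.4}$$
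A *sector* is a joint eigenspace of the particle number and the total momentum.

**Theorem 1.1.** *Assume (1.2) and fix $\mathcal E\in\frac54+\frac12\mathbb Z_+$. Let $E_N=\inf\operatorname{Spec}H_N$ and*
$$\mathsf K=\bigoplus_{n\le2N}\big(H_n-E_N-\mu(n-N)\big).$$
*There is an absolute constant $\delta>0$ such that the following holds for large $k$.*

*(i) $\mathsf K\ge0$, and its kernel is spanned by the unique ground state $\Psi_0$ of $H_N$. The spectrum of $\mathsf K$ in $[0,\mathcal E]$ consists of clusters $\mathcal C_m$, $m\in\frac12\mathbb Z_+$, lying within $C_\varepsilon k^{-1+\varepsilon}$ of $m$ for every $\varepsilon>0$. In each sector, the number of eigenvalues in $\mathcal C_m$ equals the multiplicity of $m$ for $H^0$.*

*(ii) In each sector, the eigenvalues in $\mathcal C_m$ and those of $\mathsf H_m$, listed increasingly, differ by at most $Ck^{-1-\delta}$.*

*(iii) If $d_{q_1}+\dots+d_{q_r}=m<\mathcal E$, then $c^*_{q_1}\cdots c^*_{q_r}\Psi_0$ lies within $Ck^{-\delta}$ of the spectral subspace of $\mathcal C_m$.*

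Let $E(n,q)$ be the lowest eigenvalue of $H_n$ at total momentum $q$.

**Corollary 1.2.** *(i) If $q\notin B$ has the least possible length, then*
$$E(N+1,q)-E_N=|q|^2+\Sigma(q)+O(k^{-1-\delta}).$$

*(ii) Let $\hat V(l)=g|l|^{-2}$ with $g>0$, and let $k\in\mathbb N$. Then, with $l=(0,2,0)$,*
$$E\big(N+2,(2k,0,0)\big)-2E\big(N+1,(k,1,0)\big)+E_N=-\frac{v_l}{\epsilon_l(0)}+O(k^{-1-\delta}),$$
*and the main term has exact order $k^{-1}$.*

**Remark 1.3.** (i) In our units the Coulomb correlation energy has order $k\log k$, and [CHN3] finds it with an error $O(k^{5/6+\varepsilon})$. The free levels are at distances of order $1$, and Theorem 1.1 resolves their splitting on the scale $k^{-1}$. That the known energy asymptotics cannot resolve a single cheap excitation is pointed out in [BL].

(ii) The operator estimates of [CHN1] also have errors much larger than $1$. The collective modes in [CHN2] are those of an effective Hamiltonian. The Fermi liquid properties in [BL, BLN, OY] concern trial states, and [FKT] treats correlation functions of a weakly coupled two-dimensional model. We know of no earlier determination of the low excitation energies of (1.1).

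(iii) We treat spinless particles, bounded excitation energies, and particle numbers at a bounded distance from a closed shell. We claim nothing about the thermodynamic limit. Our $\delta$ is very small and not optimized.

(iv) Several tools are borrowed. Localization in the number of excitations goes back to [LS]. The matrix $\mathsf E$ of Appendix B is taken from [CHN1], and cubic corrections to $c_p$, similar to (2.9), appear in [CHN3]. Identity (2.8) is the pull-through formula of field theory, see [BFS]. The counting arguments of Lemma A.2 are of the type used in [BR].

*Plan of the paper.* In Section 2 we prove a counterpart of [Iv, Proposition 4.1] and deduce that low-energy states contain few excitations. In Sections 3 and 4 we study the clusters and their projectors. In Section 5 we derive (1.4) and finish the proofs. Appendices A and B contain the lattice and operator estimates; they do not depend on the propositions of the main text.

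## 2. Estimates of excitation numbers

### 2.1. Notation

We write $a\lesssim b$ if $a\le Cb$, and $a\prec b$ if $a\le C_\varepsilon k^\varepsilon b$ for every $\varepsilon>0$. Constants may depend on $\mathcal E$ and on the constants in (1.2). For a family of operators put $[\![A_q]\!]=\|\sum_qA_q^*A_q\|^{1/2}$; a subscript restricts the range of $q$.

By Wick's theorem, $\bigoplus(H_n-\mu n)$ differs by a constant from $K=K_0+W$, where
$$K_0=\sum e_pn_p,\qquad e_p=\sigma_p\Big(|p|^2-\mu-\sum_{p'\in B}v_{p-p'}\Big),\qquad W=\frac12\sum_lv_l:\!\rho_l^*\rho_l\!:.$$
By Lemma A.1,
$$e_p=d_p+O(1),\qquad\text{and}\quad e_p=d_p+O(k^{-1}\log k)\ \text{ if }d_p\le k.\tag{2.1}$$
So $e_p\asymp d_p$ and $e_p\ge2/5$.

Restrict $K$ to $n\le2N$. Then $\inf K\le\langle\Omega,K\Omega\rangle=0$. Put
$$\hat K=K-\inf K,\qquad P_{\le E}=\mathbf 1(\hat K\le E),\qquad P=P_{\le\mathcal E},\qquad P^\perp=1-P,$$
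$$\mathcal N=\sum n_p,\qquad\mathcal N_+=1+\mathcal N,\qquad\omega_p=\min(1,e_p/k),\qquad\mathcal M=\sum\omega_pn_p.$$
Thus $\mathcal N\le3k\mathcal M$. For a set $I$ of momenta, $\mathcal N_I=\sum_{p\in I}n_p$.

We identify $L_{-l}$ with $L_l$ by $p\mapsto-p$. For real $\alpha\in\ell^2(L_l)$ let
$$b_{l,p}=c_{p-l}c_p,\qquad b_l(\alpha)=\sum_{p\in L_l}\alpha_pb_{l,p},$$
$$x_l(\alpha)=b_l(\alpha)+b_{-l}(\alpha)^*,\qquad y_l(\alpha)=b_l(\alpha)-b_{-l}(\alpha)^*.$$
With $\mathsf u=(1,\dots,1)$ we have $\rho_l=x_l(\mathsf u)+D_l$, where $D_l$ collects the terms of type $c^*c$.

Finally, let $q_l=q-\sigma_ql$ and $I_q=\{l:\sigma_{q_l}=-\sigma_q\}$. Then
$$[c_q,K]=e_qc_q+\sigma_qT_q,\qquad T_q=\sum_{l\in I_q}v_lc^*_{q_l}\rho_l+\sum_{l\notin I_q}v_l\rho_lc_{q_l}.\tag{2.2}$$
We abbreviate this as $T_q=\sum_lv_l:\!c^\#_{q_l}\rho_l\!:$.

### 2.2. Perturbed lower bound

Our test operator is $\frac12K_0$. Let $\theta=k^\varepsilon$ with small $\varepsilon>0$, and let $\mathcal M_\theta=\lceil\sum\min(1,e_p/\theta k)n_p\rceil$.

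**Proposition 2.1.** *Let $M\ge\theta^{10}$. On the subspace $M/2\le\mathcal M_\theta\le4M$, as quadratic forms,*
$$K-\tfrac12K_0\ge0,\qquad\pm W\le C\theta^3MK_0.$$

*Proof.* Take a unit vector $\psi$ there, and let $\mathcal K=\langle K_0\rangle$ and $\mathcal S=\{p:e_p\le\theta k\}$. At most $4M$ excitations lie outside $\mathcal S$. Also $M\lesssim k^3$ and $\mathcal K\gtrsim\theta kM$. Define $L$ by $L\min(L,k)=\theta^{1/2}M$, so that $L\ge\theta^5$.

If $Y,Y'$ are partial sums of $\rho_l$, then $Y^*Y'-{:}Y^*Y'{:}$ is a sum over their common terms. The terms $c_ic_j$, $c_i^*c_j$, $c_i^*c_j^*$ contribute $0$, $n_j$, $1-n_i-n_j$ respectively. We call these contractions.

(a) Since $\rho_l^*\rho_l\ge0$, the part $|l|\le L$ of $\langle W\rangle$ is at least
$$-\sum_{|l|\le L}v_l\big(|L_l|+|\mathcal S|+4M\big)\ge-CkL\min(L,k)\ge-C\theta^{-1/2}\mathcal K.$$

(b) Write $\rho_l=S_l+Q_l+G_l+G_{-l}^*$ with $G_l=G_l'+G_l''$. Here $S_l$ has both indices in $\mathcal S$. The sums $Q_l$ and $G_l''$ have both indices outside $\mathcal S$ and are of types $c^*c$ and $cc$. Each term of $G_l'$ has one index in $\mathcal S$ and an annihilator outside $\mathcal S$. After summation over $\pm l$ we may replace $:\!\rho_l^*\rho_l\!:$ by
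$$:\!S_l^*S_l\!:+:\!Q_l^*Q_l\!:+2:\!G_l^*G_l\!:+2\operatorname{Re}\big(S_l^*Q_l+2(S_l+Q_l)^*G_l+G_{-l}G_l\big).\tag{2.3}$$

Let $\alpha_l=\|G_l'\psi\|$ and $\beta_l=\|G_l''\psi\|$. By Cauchy–Schwarz and (A.4),
$$\alpha_l^2\lesssim\theta k|l|^{-1}\log k\sum_{p\in\mathcal S\pm l}e_p\langle n_p\rangle.$$
By (A.2) this gives $\sum\alpha_l^2/\min(|l|,k)\lesssim\theta^2k\mathcal K\log^2k$, and hence
$$\sum_{|l|>L}v_l\alpha_l^2\lesssim\frac{\theta^2\mathcal K\log k}{1+L},\qquad\sum_lv_l\alpha_l\lesssim\theta(\mathcal K/k)^{1/2}\log^2k.\tag{2.4}$$
Cauchy–Schwarz with the weights $\lambda_{l,p}$ and (A.1) give
$$\sum_l\beta_l^2\lesssim k\sum_{p,p'\notin\mathcal S}(e_p+e_{p'})\langle n_pn_{p'}\rangle\lesssim kM\mathcal K.\tag{2.5}$$
Write $Q_l=\sum\pm c^*_{p'}c_p$ with $p'=p-\sigma_pl$. Then
$$|\langle:\!Q_l^*Q_l\!:\rangle|\le\sum_{p,r}\|c_{r'}c_p\psi\|\,\|c_{p'}c_r\psi\|\le\sum_{p,r}\frac{e_p+e_{r'}}{e_{p'}+e_r}\|c_{r'}c_p\psi\|^2.\tag{2.6}$$
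By (A.3), $\sum_{|l|>L}v_l|\langle:\!Q_l^*Q_l\!:\rangle|\lesssim M\mathcal K\log^2k/(k(k+L))$.

Next, $G'$ commutes with $G''$, and
$$\|Q_l\psi\|^2\le|\langle:\!Q_l^*Q_l\!:\rangle|+4M,\quad\|G_l'^*\psi\|^2\le\alpha_l^2+C\theta k^2,\quad\|G_l''^*\psi\|^2\le\beta_l^2+|L_l|.$$
So the expectation of (2.3) lies between $-r_l$ and $2\|S_l\psi\|^2+r_l$, where
$$\begin{aligned}\sum_{|l|>L}v_lr_l\lesssim{}&\Big(\theta^2k+\frac{\theta M}k\Big)\log k+\mathcal K\Big(\frac{\theta^2\log k}{1+L}+\frac M{(1+L)^2}+\frac{M\log^2k}{k(k+L)}\Big)\\&+(\theta^{1/2}k+M^{1/2})\,\theta(\mathcal K/k)^{1/2}\log^2k\\&+(kM\mathcal K)^{1/2}\Big(\sum_{|l|>L}v_l^2(\theta k^2+|L_l|+M)\Big)^{1/2}.\end{aligned}\tag{2.7}$$
The first term comes from the contractions in $S^*S$ and $G^*G$. The last two lines come from the terms linear in $\alpha_l$ and $\beta_l$. For our $L$ the last sum is $O(\log k)$, so (2.7) is $o(\mathcal K)$. Together with (a), this proves the first claim.

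(c) For the second claim use (b) with $L=0$. Then (2.7) is $O(\theta^3M\mathcal K)$, and it remains to bound $\sum v_l\|S_l\psi\|^2$. Its contractions were counted above.

For the terms $cc$ and their adjoints, use Cauchy–Schwarz with the weights $e_pe_{p-l}$ and (A.5). Since $\sum_{\mathcal S}e_pn_p\le4\theta kM$, we get $O(\theta^2M\mathcal K)$. For the terms $c^*c$, use (2.6) without weights and (A.2). Since $\mathcal N\lesssim\theta kM$, we get $C\theta k^{-1}\log k\,\langle\mathcal N^2\rangle\lesssim\theta^3M\mathcal K$. ∎

**Proposition 2.2.** *For every $\varepsilon>0$, $\|\mathbf 1(\mathcal M>k^\varepsilon)P\|=O(k^{-\infty})$.*

*Proof.* Let $a(M)=\sup_{M'\ge M}\|K_0^{1/2}\mathbf 1(M'\le\mathcal M_\theta<2M')P\|^2$. Since $V\in L^2$ and $n\le2N$, we have $K\ge\frac12K_0-k^C$. Hence $a(M)\lesssim k^C$.

Let $\chi=\chi(\mathcal M_\theta/M)$ be a Lipschitz cutoff, equal to $1$ on $[1,2]$ and supported in $[\frac34,3]$. For a unit vector $\psi\in\operatorname{Ran}P$, with components $\psi_j=\mathbf 1(\mathcal M_\theta=j)\psi$,
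$$\langle\chi\psi,K\chi\psi\rangle=\operatorname{Re}\langle\chi^2\psi,K\psi\rangle-\frac12\sum_{|i-j|\le4}\big(\chi(i/M)-\chi(j/M)\big)^2\langle\psi_i,W\psi_j\rangle.$$
Since $\inf K\le0$, the first term on the right is at most $\mathcal E\|\chi P\|^2$. Apply Proposition 2.1 to the left side and, after polarization, to the last sum. We get $a(M)\le C\theta^3M^{-1}a(M/2)$ for $M\ge\theta^{10}$. Iterate this, and note that $\mathcal M\le\theta\mathcal M_\theta$. ∎

In particular $|n-N|\prec k$ on $\operatorname{Ran}P$, so the restriction $n\le2N$ plays no further role.

For an operator, $A\prec a$ will mean that $\|A\psi\|\prec a\|(1+\mathcal M)^s\psi\|$ for all $\psi$ with $n\le3N$, where $s$ is fixed. The meaning of $A\prec a\mathcal N_+^{1/2}$ is analogous. We use this only for polynomials in $c,c^*$ of bounded degree. These change $\mathcal M$ and $\mathcal N$ by bounded amounts, so such bounds pass to adjoints and multiply.

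By Proposition 2.2, for such $A$ with $\|A\|\le k^C$ and unit $\psi\in\operatorname{Ran}P$,
$$\|(1+\mathcal M)^sA\psi\|\prec\|A\psi\|+O(k^{-\infty}).$$
The same holds, with square summable errors, for families with $[\![A_q]\!]\le k^C$. We therefore drop powers of $\mathcal M$ without comment.

### 2.3. Dressed operators

Put $\mathcal Y=\|\mathcal N_+^{1/2}P\|$ and $\mathcal X=\mathcal Y+\sup\|DP\|$, where $D$ runs over all partial sums of all $D_l$. Below $\psi$ is a unit vector in $\operatorname{Ran}P$. If $[A,K]=\lambda A+R$, then
$$(\hat K+\lambda)AP=AP\hat K-RP.\tag{2.8}$$
For $\lambda\ge2\mathcal E$ this gives $\|AP\|\le2\lambda^{-1}\|RP\|$, and likewise for families. The objects $\mathsf E$, $\mathsf w$, $A_l(\varphi)$, $f^\lambda$, $\varphi^\lambda$ are defined in Appendix B.3.

**Proposition 2.3.** $\|c_qP\|\prec e_q^{-1}$ *and* $\|A_l(\varphi)P\|\prec\mathcal X\|\mathsf E^{-1/2}\varphi\|$.

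*Proof.* The first bound follows from (2.2), (2.8) and $T_q\prec1$, see (B.5).

The spectrum of $\mathsf E$ is covered by $O(\log k)$ intervals $[\tau,2\tau]$. We may assume that $\varphi$ lies in the spectral subspace of one of them. If $\tau\le2\mathcal E$, use (B.4). Otherwise, by (B.9), the derivative in $s$ of $e^{-s\hat K}A_l(e^{-s\mathsf E}\varphi)Pe^{s\hat K}$ has norm $\prec\mathcal X\tau^{1/2}e^{-s\tau/2}\|\varphi\|$. Integrate over $s>0$. ∎

Define
$$J_q=\sum_{l\in I_q}v_lc^*_{q_l}x_l(f^{d_q+d_{q_l}}),\qquad\tilde c_q=c_q+\sigma_qJ_q,\qquad R_q=[\tilde c_q,K]-e_q\tilde c_q.\tag{2.9}$$
Commutators are first computed for truncated sums over $l$. Our estimates allow the truncation to be removed, since $K$ is closed.

By (B.1), $J_q\prec(\sum_lv_l^2\|f^{d_q+d_{q_l}}\|_\omega^2)^{1/2}$. By (B.2), (B.10), (A.1) and (A.5), the squares of these bounds have sum $\prec1$. Using also (B.3) and (B.4), we get
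$$J_q\prec k^{-1}\mathcal N_+^{1/2},\qquad[\![J_qP]\!]\prec1,\qquad[\![\mathcal N_+^{1/2}J_qP]\!]\prec\mathcal Y.\tag{2.10}$$

**Proposition 2.4.** *Let $\eta=k^{-1/120}$ and $1\le\tau\le k$. Then*
$$[\![e_q^{-1}R_qP]\!]^2_{e_q>\tau}\prec\frac{\mathcal Y^2}{\tau^2}+\frac{\mathcal X^2}{k\tau},\qquad[\![(\hat K+e_q)^{-1}R_qP]\!]\prec\eta\mathcal X.\tag{2.11}$$

*Proof.* Write $j=q_l$, $\lambda=d_q+d_j$, $f=f^\lambda$ and $X=x_l(f)$. By (2.2),
$$\sigma_qR_q=\sum_{l\notin I_q}v_l\rho_lc_j+\sum_{l\in I_q}v_lc_j^*\big(\rho_l+[X,K]-(e_q+e_j)X\big)+\sigma_q\sum_{l\in I_q}v_lT_j^*X.$$

(a) By (B.7), (B.11) and (2.1), the bracket equals $A_l((\mathsf E+\lambda)^{-1}\mathsf w)+D_l$, up to an operator $\prec\mathcal N_+^{1/2}$. By Proposition 2.3, (B.12) and (B.3), the second sum has norm $\prec\mathcal X/k$ on $\operatorname{Ran}P$.

In the third sum the terms with $e_j\le k$ give $\prec k^{-1}\mathcal N_+^{1/2}$, by (A.2). In the other terms, with $\kappa_l=\min(1,k^2/|l|^2)$,
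$$\|f\|_\omega\prec1,\qquad\|f\|\prec\kappa_l,\qquad\|f\|_\infty\lesssim\kappa_l/k,\qquad\|f\|_1\lesssim k.$$
Write $T_j^*X=T_j^*b_l(f)+b_{-l}(f)^*T_j^*+[b_{-l}(f),T_j]^*$. By (B.1) the first two terms contribute $\prec k^{-1}$. By (B.6) and (B.3) the commutators contribute
$$\prec\sum_lv_l(kv_l+\kappa_l/k)\mathcal N_+^{1/2}\lesssim k^{-1}\mathcal N_+^{1/2}.$$

In the first sum the terms $v_lD_lc_j\psi$ with $e_j>k$ give $\prec\sum|l|^{-2}e_j^{-1}\prec k^{-1}$. Here we used $D_l\prec k$, Proposition 2.3 and (A.3). Denote the rest of the first sum by $F_q$. We have shown that $\|(\sigma_qR_q-F_q)P\|\prec\mathcal X/k$. By (A.6), it remains to consider $F_q$.

(b) By (B.2), $v_l^2\|\mathsf u\|_\omega^2\prec t_l:=\min(|l|,k)|l|^{-4}$, and $\sum t_l\prec1$. Restrict the pairs $(q,j)$ to any set. By Cauchy–Schwarz, (B.1) and (A.2), the parts of $\sum_q\|F_q\psi\|^2$ coming from $b_l(\mathsf u)$, $b_{-l}(\mathsf u)^*$ and $D_l$ are each $\prec\sum_j\|c_j\psi\|^2$, multiplied respectively by
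$$\sup_q\sum_jt_{q-j},\qquad\sup_j\sum_qt_{q-j},\qquad\sup_j\sum_q|q-j|^{-2}.\tag{2.12}$$
With the weight $e_q^{-2}\mathbf 1(e_q>\tau)$ inserted, each factor is $\prec\tau^{-2}$ by (A.2) and (A.3). This proves the first estimate.

(c) For the second estimate take $\tau=k^{1/60}$ and $R=k^{1/30}$. Only $e_q\le\tau$ remains. We split $\sum_q\|(\hat K+1)^{-1}F_q\psi\|^2$ into four parts.

If $e_j>kR^{1/2}$, then $D_l$ is absent, and (2.12) gives $\prec\sum_je_j^{-2}\prec R^{-1/2}$.

If $e_j\le kR^{1/2}$ and $|l|>R$, the factors (2.12) are $\prec R^{-1/2}$, $R^{-1}$ and $\tau/R$, by (A.2) and Lemma A.2.

For fixed $|l|\le R$, the remaining terms with $e_j>k^{1/4}$ give $\prec\sum_qe_j^{-2}\prec\tau k^{-1/4}$, by Lemma A.2(i).

For fixed $|l|\le R$ and $e_j\le k^{1/4}$, apply (B.7) with $\alpha_p=1/\lambda_{l,p}$. It gives $\epsilon_l(0)\rho_l-[y_l(\alpha),K]-D_l\prec\mathcal N_+^{1/2}$, while $y_l(\alpha)\prec\mathcal N_+^{1/2}$. Hence
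$$\|(\hat K+1)^{-1}\rho_lc_j\psi\|\prec\|\mathcal N_+^{1/2}\hat Kc_j\psi\|+\|\mathcal N_+^{1/2}c_j\psi\|+\|D_lc_j\psi\|.$$
Here $\hat Kc_j=c_j\hat K-e_jc_j-\sigma_jT_j$, and $[D_l,c_j]$ is $0$ or $\pm c_{j\pm l}$. Since $\mathcal N\prec k$ and $q$ takes $\prec k\tau$ values, the squares have sum $\prec k^{3/2}\mathcal X^2$. After multiplication by $v_l^2$ this is $\prec k^{-1/2}\mathcal X^2$.

Summation over $|l|\le R$ costs at most a factor $CR^6$. The total is
$$\prec(\tau^{-2}+R^{-1/2}+\tau/R+R^6\tau k^{-1/4})\mathcal X^2\lesssim\eta^2\mathcal X^2.\qquad∎$$

**Proposition 2.5.** $\mathcal X\prec1$.

*Proof.* (a) We first show that $\mathcal X\prec\mathcal Y$. Split a partial sum of $D_l$ according to the larger of the energies of its two indices. The part where this energy is at most $2\mathcal E$ has $\prec1$ terms. The part where it exceeds $k$ is $\prec\mathcal N_+^{1/2}$, by (B.4).

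Consider the part $D$ where it lies in $(\tau,2\tau]$, with $2\mathcal E\le\tau\le k$. By Lemma A.2(i), its indices form a set $I$ with $|I|\prec\tau^2$. Write $c_p=\tilde c_p-\sigma_pJ_p$ and use (B.4), (2.8), (2.10) and (2.11):
$$\begin{aligned}\|D\psi\|^2&\lesssim\mathcal Y^2+\sum_{e_p>\tau}\|(1+\mathcal N_I)^{1/2}c_p\psi\|^2\\&\prec\mathcal Y^2+\min(\tau^2,k)\Big(\frac{\mathcal Y^2}{\tau^2}+\frac{\mathcal X^2}{k\tau}\Big).\end{aligned}$$
So $\mathcal X\prec\mathcal Y+k^{-1/4}\mathcal X$.

(b) For $0\le E\le\mathcal E$, multiply (2.8) for $\tilde c_q$ by $1-P_{\le E-1/4}$ on the left and by $P_{\le E}$ on the right. Since $e_q\ge2/5$, (2.11) gives
$$[\![(1-P_{\le E-1/4})\tilde c_qP_{\le E}]\!]\prec\eta\mathcal Y.\tag{2.13}$$
Let $u(E,s)=\|\mathcal N^{1/2}\mathbf 1(\mathcal N\ge s)P_{\le E}\|=[\![\mathbf 1(\mathcal N\ge s-1)c_qP_{\le E}]\!]$. By (2.10) and (2.13),
$$u(E,s)\le C_\varepsilon k^\varepsilon(1+\eta\mathcal Y)+\mathcal Y(s-1)^{-1/2}u(E-\tfrac14,s-1).$$
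We may assume that $\mathcal Y$ is large, and take $s=\mathcal Y^2/2$. After at most $4\mathcal E+1$ steps the energy is negative and $u$ vanishes. So $u(\mathcal E,s)\prec1+\eta\mathcal Y$. Since $\mathcal Y^2\le1+s+u(\mathcal E,s)^2$, we get $\mathcal Y\prec1$. ∎

## 3. Estimates of eigenvalues

Let $\Lambda=\{q:d_q\le3\mathcal E\}$. It has $\prec k$ points, so $[\![J_qP]\!]_\Lambda\prec k^{-1/2}$. Section 2 and (2.1) yield
$$[\![\tilde c_qP]\!]_{\Lambda^c}\prec\eta,\qquad[\![(\hat K+1)^{-1}\big((\hat K+d_q)c_q-c_q\hat K\big)P]\!]_\Lambda\prec\eta.\tag{3.1}$$
Let $\Psi_0$ be a unit vector in $\ker\hat K$. By (2.13) with $E=0$, we have $\|\mathcal N_\Lambda^{1/2}\Psi_0\|\prec\eta$. We now show that all other low-energy states have excitations in $\Lambda$.

**Proposition 3.1.** *If $\psi\in\operatorname{Ran}P$ is a unit vector orthogonal to $\Psi_0$, then $\|\mathbf 1(\mathcal N_\Lambda=0)\psi\|\prec\eta$.*

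*Proof.* For any $\psi\in\operatorname{Ran}P$ with $\|\psi\|\lesssim1$, put $\chi=\mathbf 1(\mathcal N_\Lambda=0)\psi$. Let $\eta'$ denote quantities $\prec\eta$. It suffices to prove
$$\|\chi\|\le C|\langle\Omega,\psi\rangle|+\eta'.\tag{3.2}$$
Indeed, (3.2) gives $|\langle\Omega,\Psi_0\rangle|\gtrsim1$. Choose $t=O(1)$ with $\psi-t\Psi_0\perp\Omega$. Then (3.2) gives $\|\chi-t\Psi_0\|\prec\eta$. If $\psi\perp\Psi_0$, the scalar product with $\Psi_0$ shows that $|t|\prec\eta$.

(a) We have
$$\sum_qc_q^*\tilde c_q=\mathcal N+\mathcal Q,\qquad\mathcal Q=2\sum_lv_l\sum_{p\in L_l}b_{l,p}^*X_{l,p},\qquad X_{l,p}=x_l(f^{\lambda_{l,p}}).$$
Let $\nu_l=\sum_{p\in L_l}n_pn_{p-l}$, so that $\nu_l\le\mathcal N$ and $\sum\nu_l\le\mathcal N^2$. For any vectors $\zeta,\zeta_{l,p}$,
$$\Big|\Big\langle\zeta,\sum_{l,p}v_lb^*_{l,p}\zeta_{l,p}\Big\rangle\Big|\le\sum_lv_l\|\nu_l^{1/2}\zeta\|\Big(\sum_p\|\zeta_{l,p}\|^2\Big)^{1/2}.\tag{3.3}$$

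A prime on an operator will mean that all pairs $b$ with an index in $\Lambda$ are deleted. Primed operators commute with $\mathcal N_\Lambda$. By (B.10) and (A.1), the matrix $(f^{\lambda_{l,p}}_{p'})$ has squared Hilbert–Schmidt norm $O(k^2)$. By (A.5), its deleted rows and columns contribute $\prec k$. So (3.3) and (B.4) give $\|\mathcal N_+^{-1}(\mathcal Q-\mathcal Q')\psi\|\prec k^{-1/2}$. With (3.1) we obtain $\|\mathcal N_+^{-1}(\mathcal N-\mathcal N_\Lambda+\mathcal Q')\psi\|\prec\eta$, and hence
$$\|\mathcal N_+^{-1}(\mathcal N+\mathcal Q')\chi\|\le\eta'.\tag{3.4}$$

(b) By (B.11), $X'_{l,p}=A_l'(\varphi)+A'_{-l}(\varphi)^*$ with $\varphi=\varphi^{\lambda_{l,p}}$. Proposition 2.3, (B.12) and the bound on the deleted entries give
$$\sum_p\|A'_{\pm l}(\varphi)\chi\|^2\le\sum_p\|A'_{\pm l}(\varphi)\psi\|^2\prec k.$$
The norm of $[A',A'^*]$ is at most a constant times the sum of the squared coefficients of $A'$. Therefore
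$$\Big(\sum_p\|X'_{l,p}\chi\|^2\Big)^{1/2}\le Ck(\|\chi\|+\eta').$$
Pair $(\mathcal N+\mathcal Q')\chi$ with $\zeta=(\mathcal N+s)^{-1}\chi$, $s\ge1$. In (3.3) use $\nu_l\le\mathcal N$ for $|l|\le s^{1/3}$, and $\sum\nu_l\le\mathcal N^2$ for the other $l$. This gives
$$\langle\chi,\mathcal N(\mathcal N+s)^{-1}\chi\rangle\le Cs^{-1/6}\|\chi\|^2+\eta'\|\chi\|.$$
So for a large constant $s$, independent of $k$, we have $\|\chi\|\le C\|\mathbf 1(\mathcal N\le s)\chi\|+\eta'$.

(c) Write $\mathcal Q'=\mathcal Q_0+\mathcal Q_+$, where $\mathcal Q_0$ preserves $\mathcal N$ and $\mathcal Q_+$ raises it by $4$. The matrix $(f^{\lambda_{l,p}}_{p'})$ is non-negative by (B.10), so $\mathcal Q_0\ge0$. By (3.3), $\mathcal Q_+$ is bounded on $\mathcal N\le s$, uniformly in $k$. For $\chi_j=\mathbf 1(\mathcal N=j)\chi$ and $1\le j\le s$, (3.4) now gives $\|\chi_j\|\le C\|\chi_{j-4}\|+\eta'$. Since $\|\chi_0\|=|\langle\Omega,\psi\rangle|$, we arrive at (3.2). ∎

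**Proposition 3.2.** *Theorem 1.1(i) holds with clusters of width $\prec\eta$. In particular, $\hat K=\mathsf K$.*

*Proof.* Let $\psi\perp\Psi_0$ be a unit eigenvector of $\hat K$ with eigenvalue $E\le\mathcal E$. By Proposition 3.1, $\sum_\Lambda\|c_q\psi\|^2\ge\frac12$. By (3.1), $|E-E'-d_q|\prec\eta$ for some $q\in\Lambda$ and some eigenvalue $E'$ of $\hat K$. Since $d_q\in\frac12+\mathbb Z_+$, induction shows that $E$ is at distance $\prec\eta$ from a positive element of $\frac12\mathbb Z$.

All this holds uniformly for the potentials $sV$, $0\le s\le1$. In each sector the eigenvalues of $\hat K$ depend continuously on $s$, and they cannot cross the points $m+\frac14\le\mathcal E$. At $s=0$ we have $\hat K=H^0$. So the multiplicities are as claimed. In particular $\Psi_0$, like $\Omega$, has $N$ particles and momentum $0$. ∎

## 4. Estimates of projectors

Let $P_m$ be the spectral projector of $\mathcal C_m$. Let $\Phi$ be the normalized vector $\mathbf 1(\mathcal N_\Lambda=0)\Psi_0$; then $\|\Phi-\Psi_0\|\prec\eta$. The vectors $\prod_{q\in I}c_q^*\,\Phi$, $I\subset\Lambda$, are orthonormal and span a copy of the Fock space over $\Lambda$. Let $\Pi_m$ be the projector onto the span of those with $\sum_Id_q=m$, and let $\Pi=\sum_{m<\mathcal E}\Pi_m$. Projectors with negative index are zero. Then
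$$c_q\Pi_m=\Pi_{m-d_q}c_q\quad(q\in\Lambda),\qquad\|\mathcal N_+^{1/2}\Pi\|\prec1,\tag{4.1}$$
and Proposition 2.2 holds for $\Pi$ as well.

**Proposition 4.1.** *For $m<\mathcal E$, $\|P_m-\Pi_m\|\prec\eta$. Moreover,*
$$\|P^\perp c_jP\|\prec\min(\eta,e_j^{-1})\ \text{ for all }j,\qquad\|c_jP\|\prec\min(\eta,e_j^{-1})\ \text{ for }j\notin\Lambda.\tag{4.2}$$

*Proof.* On the range of $1-P_{m-d_q}$ we have $|\hat K+d_q-m|\gtrsim\hat K+1$. So (3.1) and Proposition 3.2 give
$$[\![(1-P_{m-d_q})c_qP_m]\!]_\Lambda\prec\eta.\tag{4.3}$$
Together with (3.1), (2.10) and Proposition 2.3, this implies (4.2).

We prove $\|(1-\Pi_m)P_m\|\prec\eta$ by induction. The case $m=0$ is known. For $m>0$, by (4.1),
$$\|(1-\Pi_m)P_m\|\le\|\mathbf 1(\mathcal N_\Lambda=0)P_m\|+[\![(1-\Pi_{m-d_q})c_qP_m]\!]_\Lambda.$$
Now use Proposition 3.1, (4.3) and the induction hypothesis. By Proposition 3.2, $P_m$ and $\Pi_m$ have the same finite rank. So this one-sided bound implies the two-sided one, as in [Iv, Lemma 3.2]. ∎

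**Lemma 4.2.** *Let $Y$ change the total momentum by a non-zero vector, and let $\|\Pi[c_q^\#,Y]\Pi\|\le a$ for all $q\in\Lambda$ and both $c^\#=c,c^*$. Then $\|\Pi Y\Pi\|\prec k^{1/2}a$.*

*Proof.* We have $\Pi_0Y\Pi_0=0$. For $m'>0$, by (4.1),
$$\|\Pi_{m'}Y\Pi_m\|\le[\![c_q\Pi_{m'}Y\Pi_m]\!]_\Lambda\le|\Lambda|^{1/2}a+C\max_q\|\Pi_{m'-d_q}Y\Pi_{m-d_q}\|.$$
For $m'=0<m$ apply this to $Y^*$. Induction finishes the proof. ∎

Let $\rho_l^\Lambda$ be the part of $\rho_l$ with both indices in $\Lambda$. By Lemma A.2(i) it has $\prec1$ terms. The next statement expresses screening: between the projectors $P$, the large operator $\rho_l$ reduces to a multiple of $\rho_l^\Lambda$.

**Proposition 4.3.** *Uniformly in $l\ne0$, $\ \|P\rho_lP-\epsilon_l(0)^{-1}\Pi\rho_l^\Lambda\Pi\|\prec\eta^{1/5}$.*

*Proof.* Let $\tau=\eta^{-2/5}$ and $\alpha_p=\mathbf 1(\lambda_{l,p}>\tau)/\lambda_{l,p}$. By (B.7),
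$$\Big(1+2v_l\sum_p\alpha_p\Big)\rho_l=D_l+x_l(\mathbf 1_{\lambda\le\tau})+[y_l(\alpha),K]-r_l(\alpha)-r_{-l}(\alpha)^*.\tag{4.4}$$
By Lemma A.2(i), the factor on the left differs from $\epsilon_l(0)$ by $\prec\tau/k$.

(a) The vector $\Phi$ has definite particle number and momentum. So $\Pi a^*_{p-l}a_p\Pi=0$ unless both indices lie in $\Lambda$.

Also $\|D_l\Pi\|\prec1$. For the terms with no index in $\Lambda$ this follows from Proposition 2.5, and for the others from (B.4). The sum $x_l(\mathbf 1_{\lambda\le\tau})$ has $\prec\tau^2$ terms. By Proposition 4.1, the first two terms on the right of (4.4), placed between the projectors $P$, equal $\Pi\rho_l^\Lambda\Pi$ up to $\prec\tau^2\eta=\eta^{1/5}$.

It remains to prove $\|PYP\|\prec\eta^{1/5}$ for $Y=b_l(\alpha)$ and $Y=r_l(\alpha)$. Split $\alpha=\alpha'+\alpha''$, where $\alpha'$ is the part with $\lambda_{l,p}\le k^{3/4}$.

(b) The support of $\alpha'$ has $\prec k^{3/2}$ points, and $\|v*\alpha'\|\le\|v\|\,\|\alpha'\|_1\prec k^{-1/4}$. By Cauchy–Schwarz,
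$$\sum_p\alpha_p'\big(\|c_p\psi\|+\|c_{p-l}\psi\|\big)\prec\tau^{-1/2}+\eta+k^{-1/4}.$$
The first term comes from the indices in $\Lambda$, by Lemma A.2(i). For the other indices we wrote $c=\tilde c-\sigma J$ and used (3.1) and (2.10). By (B.8), this settles $\alpha'$.

(c) We have $\|\alpha''\|_\infty+\|v*\alpha''\|_\infty\prec k^{-3/4}$. So the quadratic terms of $b_l(\alpha'')$ and $r_l(\alpha'')$ have commutators $\prec k^{-3/4}$ with every $c_q^\#$.

The anticommutator $\{c_q^\#,T_p\}$ consists of at most one term $v_{p-q}\rho_{\pm(p-q)}$ and a sum $\sum_{l'}\pm v_{l'}:\!c^\#_{p_{l'}}c^\#_{q\pm l'}\!:$. This sum is $\prec k^{-1}$ by (B.3). Hence, by (B.5), the quartic terms in (B.8) have commutators $\prec\|\alpha''\|_\infty+k^{-1}\mathcal N_+^{1/2}$.

Lemma 4.2 gives $\|\Pi Y\Pi\|\prec k^{-1/4}$. Since $Y\prec\mathcal N_+^{1/2}$, replacing $\Pi$ by $P$ costs $\prec\eta$. ∎

## 5. Landau Hamiltonian

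Put
$$\delta_j=\min(\eta^{1/5},e_j^{-1}),\qquad z_j=\sum_iv_{j-i}e_i^{-1},\qquad\mathsf m_l(\lambda)=\langle\mathsf w,\mathsf E^{-1}(\mathsf E+\lambda)^{-1}\mathsf w\rangle.$$

**Proposition 5.1.** *Let $c^\#_{j_{-l}}$ be the factor accompanying $\rho_{-l}$ in $T_j$. Then*
$$\big\|P\rho_lP^\perp c_jP+\sigma_jv_l\mathsf m_l(d_j)\,Pc^\#_{j_{-l}}P\big\|\prec\delta_j+\kappa_lz_j.$$

*Proof.* Let $Z=P^\perp c_jP$, $\lambda=\max(d_j,\eta^{-1/2})$, $A=A_l(\varphi^\lambda)$ and $\varphi_0=\frac12\mathsf E^{-1}\mathsf w$. We write $\equiv$ for equality up to an operator of norm $\prec\delta_j$.

We have $\rho_l=A_l(\varphi_0)+A_{-l}(\varphi_0)^*+D_l$. By Propositions 2.3 and 2.5, the last two terms have norm $\prec1$ after multiplication by $P$ on the left. By (B.9), the same is true of $A_l(\varphi_0)-[A,K]-\lambda A$. Also $\|PA\|\prec1$. So (4.2) gives
$$P\rho_lZ\equiv P\big([A,K]+\lambda A\big)Z\equiv PA(\hat K+e_j)Z\equiv-\sigma_jPAP^\perp T_jP.$$
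The last step uses $(\hat K+e_j)Z=Z\hat K-\sigma_jP^\perp T_jP$.

By Proposition 2.3 and (B.12), $\|AP\|\prec1/\lambda\lesssim\delta_j$. Since $T_j\prec1$, it follows that $PAP^\perp T_jP\equiv P[A,T_j]P$.

Now apply (B.6). The coefficients of $A$ are $O(1/\lambda)$ and have $\ell^2$-norm $\prec\kappa_l$. In the middle sum of (B.6), each $c_i$ or $c_i^*$ stands next to a projector $P$, on its right or left respectively. So this sum has norm $\prec\kappa_lz_j$ by Proposition 2.3. The constant in (B.6) is
$$\langle\Omega,[A,\rho_{-l}]\Omega\rangle=2\langle\mathsf w,\varphi^\lambda\rangle=\mathsf m_l(\lambda).$$
Finally $|\mathsf m_l'|\prec1$ by (B.12), so we may replace $\lambda$ by $d_j$. ∎

Let
$$s_q=\sigma_q\big(|q|^2+\Sigma(q)-\mu\big)-d_q,\qquad\mathsf U=\sum_{q\in\Lambda}s_qn_q+\frac12\sum_l\frac{v_l}{\epsilon_l(0)}:\!\rho^\Lambda_{-l}\rho^\Lambda_l\!:.$$
By (B.13) and (1.3),
$$s_q=e_q-d_q-\sum_j\sigma_q\sigma_jv_{q-j}^2\,\mathsf m_{q-j}(d_j).\tag{5.1}$$
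Since $\mathsf m_l\lesssim k$, we have $|s_q|\prec k^{-1}$ on $\Lambda$.

**Proposition 5.2.** *With $\eta_1=\eta^{1/144}$,*
$$[\![P([c_q,K]-d_qc_q)P-\Pi[c_q,\mathsf U]\Pi]\!]_\Lambda\prec\eta_1k^{-1},\qquad[\![\Pi[c_q,\mathsf U]\Pi]\!]_\Lambda\prec k^{-1}.$$

*Proof.* In each term of $\sigma_qPT_qP$ insert $P+P^\perp$ between $\rho_l$ and $c_j^\#$, where $j=q_l$.

To the terms with $P^\perp$ apply Proposition 5.1 if $l\notin I_q$. If $l\in I_q$, apply its adjoint, with $-l$ in place of $l$. In both cases the main term is $-\sigma_q\sigma_jv_l^2\mathsf m_l(d_j)Pc_qP$. By (5.1), these terms and $(e_q-d_q)Pc_qP$ add up to $s_qPc_qP$. By (4.1) and Proposition 4.1, $[\![Pc_qP-\Pi c_q\Pi]\!]_\Lambda\prec\eta$.

To the terms with $P$ apply Propositions 4.1 and 4.3. Up to errors $\prec v_l\delta_j$, those with $j\notin\Lambda$ vanish and the others equal $\sigma_qv_l\epsilon_l(0)^{-1}\Pi:\!c_j^\#\rho_l^\Lambda\!:\Pi$. These add up to the contribution of the quartic part of $\mathsf U$ to $\Pi[c_q,\mathsf U]\Pi$.

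It remains to estimate the norm in $\ell^2(\Lambda)$ of
$$q\mapsto\sum_jv_{q-j}(\delta_j+\kappa_{q-j}z_j).$$
We have $\sum_jv_{q-j}\kappa_{q-j}v_{j-i}\lesssim k^{-2}\min(r^{-1},kr^{-2})$ with $r=1+|q-i|$. So by (A.6) the terms with $z_j$ give $\prec k^{-2}$ for each $q$. By (A.3), so do the terms $\delta_j$ with $e_j>k$. Their norm in $\ell^2(\Lambda)$ is $\prec k^{-3/2}$.

Now let $e_j\le k$. For fixed $l$, Lemma A.2(i) gives $\sum_{q\in\Lambda}\delta_{q_l}^2\prec\eta^{1/5}$. So the terms with $|l|\le R$ have norm $\prec k^{-1}R\eta^{1/10}$. By (A.7), those with $|l|>R$ have norm $\prec k^{-1}R^{-1/12}$. Take $R=\eta^{-1/12}$.

The second claim follows from (A.7), $|s_q|\prec k^{-1}$ and $\|\rho_l^\Lambda\|\prec1$. ∎

*Proof of Theorem 1.1.* Let $\Delta_m=(\hat K-m)P_m$, $\Delta=\max_m\|\Delta_m\|$ and $\mathsf U_m=\Pi_m\mathsf U\Pi_m$. Replacing $\Phi$ by $\Omega$ identifies $m+\mathsf U_m$ with $\mathsf H_m$ and preserves the sectors.

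Put $C_q=P_{m-d_q}c_qP_m$. We have the exact identities
$$\begin{aligned}C_q\Delta_m-\Delta_{m-d_q}C_q&=P_{m-d_q}\big([c_q,K]-d_qc_q\big)P_m,\\c_q\mathsf U_m-\mathsf U_{m-d_q}c_q&=\Pi_{m-d_q}[c_q,\mathsf U]\Pi_m.\end{aligned}$$
By (4.1) and Proposition 4.1, $[\![C_q-c_q\Pi_m]\!]_\Lambda\prec\eta$. Subtract the identities and use Proposition 5.2. For $\Xi_m=\Pi_m\Delta_m\Pi_m-\mathsf U_m$ we get
$$[\![c_q\Xi_m-\Xi_{m-d_q}c_q]\!]_\Lambda\prec\eta_1k^{-1}+\eta\Delta.$$
Now $\Xi_0=0$, and $1\le\mathcal N_\Lambda\le2\mathcal E$ on $\operatorname{Ran}\Pi_m$ for $m>0$. Induction in $m$ gives $\|\Xi_m\|\prec\eta_1k^{-1}+\eta\Delta$. The same induction gives $\|\mathsf U_m\|\prec k^{-1}$. Hence $\Delta\prec k^{-1}+\eta\Delta$, that is, $\Delta\prec k^{-1}$. With Proposition 3.2 this proves (i).

The polar decomposition of $P_m\Pi_m$ gives a unitary map $O_m:\operatorname{Ran}\Pi_m\to\operatorname{Ran}P_m$. It preserves the sectors, and $\|O_m-\Pi_m\|\prec\eta$. Therefore $\|O_m^*\Delta_mO_m-\mathsf U_m\|\prec\eta_1k^{-1}$, and the min-max principle gives (ii). Statement (iii) follows from Proposition 4.1 and $\|\Phi-\Psi_0\|\prec\eta$. ∎

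*Proof of Corollary 1.2.* In (i), $d_q\le5/2$ by the three-square theorem. The lowest eigenspace of $H^0$ in the sector is spanned by $c_q^*\Omega$, so Theorem 1.1(ii) applies to a $1\times1$ matrix.

In (ii), the lowest eigenspace of $H^0$ in the sector with $N+2$ particles is spanned by two states. They have particles at $(k,\pm1,0)$ and at $(k,0,\pm1)$ respectively. By cubic symmetry the four self-energies coincide and the off-diagonal element of $\mathsf H_1$ vanishes. Each diagonal element of the interaction equals $-v_l/\epsilon_l(0)$, and $1\le\epsilon_l(0)\le C$ by (A.1). ∎

## Appendix A. Properties of lattice sums

Terms with $p=q$ are omitted from sums of negative powers of $|p-q|$. We use one published estimate, from [CHN1, Appendix A]: uniformly in $l\ne0$ and large $k$,
$$\sum_{p\in L_l}\lambda_{l,p}^{-1}\le Ck.\tag{A.1}$$
Clearly $|L_l|\lesssim k^2\min(|l|,k)$. For $p\in L_l$ we have $\lambda_{l,p}=d_p+d_{p-l}\ge1$, and $\lambda_{l,p}\asymp|l|^2$ if $|l|>4k$.

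**Lemma A.1.** *Estimates (2.1) hold. Let $1\le\theta\le k$, $R\ge0$ and $\mathcal S=\{e_p\le\theta k\}$. Then*
$$|\mathcal S|\lesssim\theta k^2,\qquad\sum_{p\in\mathcal S}\frac1{|p-q|^2}\lesssim\theta\log k,\qquad\sum_{p\in\mathcal S,\,|p-q|>R}\frac1{|p-q|^3}\lesssim\frac\theta{1+R},\tag{A.2}$$
$$\sum_{|p-q|>R}\frac1{|p-q|^2(k+e_p)}\lesssim\frac{\log^2k}{k+R},\tag{A.3}$$
$$\sum_{p\notin\mathcal S,\ p-l\in\mathcal S}\frac1{e_p}\lesssim\frac{\theta k\log k}{|l|}.\tag{A.4}$$

*Proof.* We first argue with $d_p$ in place of $e_p$. For $k\le\tau\lesssim k^2$, the unit cubes centred at the points with $d_p\le\tau$ lie in a spherical layer of thickness $O(\tau/k)$. So a ball of radius $r\ge1$ contains $O(\min(r,k)^2\tau/k)$ of these points. Dyadic summation gives (A.2) and the part $|p|\le2k$ of (A.3). In the remaining part $d_p\asymp|p|^2$, and comparison with an integral gives $O(1/(k+R))$.

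Estimate (A.4) is clear for $|l|>4k$. Otherwise, note that in the coordinates $a=|x|^2$, $b=|x-l|^2$ the volume element is $\pi\,da\,db/(2|l|)$. So for $\tau\ge\theta k$ there are $O(\theta k\tau/|l|)$ points with $d_{p-l}\lesssim\theta k$ and $d_p\le\tau$. Sum dyadically.

Finally, $\sum_{p'\in B}v_{p-p'}=O(1)$ for all $p$. If $d_p\le k$, replace $\sum_{p'\in B}|p-p'|^{-2}$ by the integral over $|x|\le|p|$, which equals $2\pi|p|$. The error is $O(\log k)$, by (A.2) for the boundary layer and by $\sum_{|l|\le3k}|l|^{-3}\lesssim\log k$ for the interior. The remainder in (1.2) also gives $O(\log k)$. This proves (2.1), and so $e_p\asymp d_p$. ∎

**Lemma A.2.** *Let $a,b\lesssim k^2$ and $R\ge1$.*

*(i) For $l\ne0$ there are $\prec1$ lattice points with $|p|^2=a$ and $|p-l|^2=b$.*

*(ii) A ball of radius $R$ contains $\prec R$ lattice points with $|p|^2=a$. If $a\asymp k^2$ and $R\le k^{2/3}$, it contains $\prec R^{5/6}$ of them.*

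*Proof.* (i) We count the points with $|p|^2=a$ and a given value of $p\cdot l$, where $0<|l|\lesssim k$. Choose an integer vector $l'\perp l$ with $0<|l'|\le|l|$, and put $l''=l\times l'$. Then
$$|l|^2(p\cdot l')^2+(p\cdot l'')^2=|l'|^2\big(a|l|^2-(p\cdot l)^2\big).$$
In an imaginary quadratic field, the number of integers of a given positive norm is at most six times the number of divisors of that norm. The divisor bound gives the claim.

(ii) For the first bound, fix $p_3$ and use the count just proved. For the second, let $p_0$ be one of the points and let $Q=R^{1/3}$. By Dirichlet's theorem there is an integer vector $l$ with $0<|l|\lesssim Q$, at distance $O(Q^{-1/2})$ from the line $\mathbb Rp_0$. The component of $p-p_0$ along $p_0$ is $O(R^2/k)$. So $p\cdot l$ takes $O(1+QR^2/k+RQ^{-1/2})=O(R^{5/6})$ values. ∎

Summation over $a$ and $b$, with elementary bounds for $|l|>4k$ and $|p|>2k$, gives
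$$\sum_{p\in L_l}\lambda_{l,p}^{-2}\prec\kappa_l^2,\qquad\sum_{p\in L_l,\ |p|\le5k}\frac1{e_pe_{p-l}}\prec1,\tag{A.5}$$
$$\sum_{|p-q|\le R}e_p^{-1}\prec R,\qquad\sum_{e_p\ge\tau}e_p^{-2}\prec\frac k\tau\quad(\tfrac25\le\tau\le k^2).\tag{A.6}$$
We also need
$$\sum_{q\in\Lambda}\Big(\sum_{e_j\le k,\ R\le|j-q|<2R}\frac1{|j-q|^2e_j}\Big)^2\prec R^{-1/6}.\tag{A.7}$$
Indeed, for $R\le k^{2/3}$ the inner sum is $\prec R^{-7/6}$ by (ii), and its sum over $q$ is $\prec R$ by (i). For $R>k^{2/3}$ the left side is $\prec k/R^2\le R^{-1/2}$, by (A.6).

## Appendix B. Properties of pair operators

### B.1. Bounds

Put $\|\alpha\|_\omega^2=\sum_{p\in L_l}\alpha_p^2/(\omega_p\omega_{p-l})$. Then $\|b_l(\alpha)\psi\|^2\le\|\alpha\|_\omega^2\sum_p\omega_p\omega_{p-l}\|b_{l,p}\psi\|^2$. Summation and duality give
$$\sum_l\frac{\|b_l(\alpha^l)\psi\|^2}{\|\alpha^l\|_\omega^2}\le\|\mathcal M\psi\|^2,\qquad\Big\|\sum_lb_l(\alpha^l)^*\psi_l\Big\|^2\lesssim\sum_l\|\alpha^l\|_\omega^2\|(1+\mathcal M)\psi_l\|^2.\tag{B.1}$$
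By (A.5) and (A.6),
$$\|\alpha\|_\omega\prec\|\alpha\|+k\|\alpha\|_\infty.\tag{B.2}$$
Next,
$$\begin{aligned}\sum_lv_l\|c_{j\pm l}\psi\|&\prec k^{-1}\|(1+\mathcal M)^{1/2}\psi\|,\\\Big\|\sum_lv_lc^*_{j\pm l}\psi_l\Big\|&\prec k^{-1}\sup_l\|(1+\mathcal M)^{1/2}\psi_l\|.\end{aligned}\tag{B.3}$$
Indeed, for $e_{j\pm l}\le k$ use the triangle inequality and (A.2). For the other terms use $\|v\|\lesssim k^{-1}$, the bound $\sum_{e_p>k}n_p\le\mathcal M$, and duality.

Let $Y=\sum_py_p:\!a^*_{p-l}a_p\!:$, and let $D=\sum_{p\in I}\pm c^*_{p'}c_p$, where $p\mapsto p'$ is a bijection from $I$ to $I'$. Then
$$\|Y\psi\|\lesssim\|y\|\,\|\mathcal N_+^{1/2}\psi\|,\qquad\|D\psi\|^2\le\langle\psi,\mathcal N_I(1+\mathcal N_{I'})\psi\rangle.\tag{B.4}$$
The first bound is Cauchy–Schwarz, with duality for the terms $c^*c^*$. The second is (2.6) without weights. In particular $D_l\prec k$.

Finally, for any coefficients $|u_l|\le1$,
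$$\sum_lu_lv_l:\!c^\#_{j\pm l}\rho_l\!:\ \prec1.\tag{B.5}$$
For the parts $b_l(\mathsf u)$ and $b_{-l}(\mathsf u)^*$ of $\rho_l$, this follows from (B.1), since $\sum v_l^2\|\mathsf u\|_\omega^2\prec1$. For $D_l$ it follows from (B.3).

### B.2. Commutators

**Lemma B.1.** *Let $Y=\sum y_pa^*_{p-l}a_p$ with $l\ne0$, where $y$ is supported on $O(k^3)$ points. Then*
$$[Y,T_j]=v_l\langle\Omega,[Y,\rho_{-l}]\Omega\rangle\,c^\#_{j_{-l}}+\sum_{l'}v_{l'}:\!c^\#_{j_{l'}}Y_{l'}\!:+Y'.\tag{B.6}$$
*Here $Y'\prec\|y\|_\infty$, and the $Y_{l'}$ are quadratic operators as in (B.4), with coefficients of norm at most $2\|y\|$.*

*Proof.* The commutators $[Y,\rho_{l'}]$ give the first two terms. A constant appears only for $l'=-l$. The commutators $[Y,c^\#_{j_{l'}}]$ give a sum of the form (B.5) with coefficients bounded by $\|y\|_\infty$, up to the order of the factors. Reordering costs at most $\|y\|_\infty\sum v_{l'}$, where $l'$ takes $O(k^3)$ values. This sum is $O(1)$. ∎

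**Lemma B.2.** *Let $\mathsf h=\operatorname{diag}(\lambda_{l,p})$.Ed Then*
$$[b_l(\alpha),K]=b_l(\mathsf h\alpha)+v_l\langle\mathsf u,\alpha\rangle\rho_l+r_l(\alpha),\qquad r_l(\alpha)\prec\|\alpha\|\mathcal N_+^{1/2},\tag{B.7}$$
*where*
$$\begin{aligned}r_l(\alpha)={}&\sum_p\alpha_p\big((e_p+e_{p-l}-\lambda_{l,p})b_{l,p}-T_pc_{p-l}-T_{p-l}c_p\big)\\&-\sum_p(v*\alpha)_pa^*_{p-l}a_p.\end{aligned}\tag{B.8}$$

*Proof.* Apply (2.2) to both factors of $b_{l,p}$, and use
$$\{c_{p-l},T_p\}=v_l\rho_l-\sum_{l'}v_{l'}a^*_{p-l-l'}a_{p-l'}.$$
The estimate follows from (2.1), (B.4), $T_p\prec1$ and $\|v*\alpha\|\lesssim\|\alpha\|$. For the last bound, the part $|l'|\le k$ of $v$ has $\ell^1$-norm $O(1)$. The rest has $\ell^2$-norm $O(k^{-3/2})$, while $\|\alpha\|_1\lesssim k^{3/2}\|\alpha\|$. ∎

### B.3. Diagonalization

On the real space $\ell^2(L_l)$ put
$$\mathsf w=\mathsf h^{1/2}\mathsf u,\qquad\mathsf E=\big(\mathsf h^2+2v_l|\mathsf w\rangle\langle\mathsf w|\big)^{1/2},\qquad A_l(\varphi)=x_l(\mathsf h^{-1/2}\mathsf E\varphi)+y_l(\mathsf h^{1/2}\varphi).$$
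We have $\mathsf h^2\le\mathsf E^2\le\epsilon_l(0)\mathsf h^2$. By (A.1) and operator monotonicity of the square root, $\mathsf h\le\mathsf E\le C\mathsf h$. So the coefficients of $A_l(\varphi)$ have norm $O(\|\mathsf E^{1/2}\varphi\|)$. From (B.7) and its adjoint,
$$[A_l(\varphi),K]-A_l(\mathsf E\varphi)-2v_l\langle\mathsf w,\varphi\rangle D_l\prec\|\mathsf E^{1/2}\varphi\|\,\mathcal N_+^{1/2}.\tag{B.9}$$
Here $v_l|\langle\mathsf w,\varphi\rangle|\lesssim\|\mathsf E^{1/2}\varphi\|$, because $v_l|L_l|^{1/2}\lesssim1$.

For $\lambda\ge0$ let
$$f^\lambda=\mathsf h^{-1/2}(\mathsf E+\lambda)^{-1}\mathsf w,\qquad\varphi^\lambda=\tfrac12\mathsf E^{-1}(\mathsf E+\lambda)^{-1}\mathsf w.$$
The rank-one resolvent formula gives $(\mathsf E^2+t^2)^{-1}\mathsf w=\epsilon_l(t)^{-1}(\mathsf h^2+t^2)^{-1}\mathsf w$. Combine it with
$$\frac1{a+b}=\frac2\pi\int_0^\infty\frac{t^2\,dt}{(t^2+a^2)(t^2+b^2)}.$$
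We obtain
$$0\le f_p^\lambda=\frac2\pi\int_0^\infty\frac{t^2\,dt}{(t^2+\lambda^2)(t^2+\lambda_{l,p}^2)\,\epsilon_l(t)}\le\frac1{\lambda+\lambda_{l,p}}.\tag{B.10}$$
For $\lambda>0$, the same formula shows that the entries of $2\mathsf h^{1/2}\varphi^\lambda=\lambda^{-1}\mathsf h(f^0-f^\lambda)$ obey the same bound. So the coefficients of $A_l(\varphi^\lambda)$ are at most $(\lambda+\lambda_{l,p})^{-1}$ in absolute value.

Directly from the definitions,
$$\begin{aligned}A_l\big((\mathsf E+\lambda)^{-1}\mathsf w\big)&=x_l(\mathsf u-\lambda f^\lambda)+y_l(\mathsf hf^\lambda),\\x_l(f^\lambda)&=A_l(\varphi^\lambda)+A_{-l}(\varphi^\lambda)^*.\end{aligned}\tag{B.11}$$
Since $\mathsf E^{-1}\le\mathsf h^{-1}$, (A.5) gives
$$\|\mathsf E^{1/2}\varphi^\lambda\|+\lambda\|\mathsf E^{-1/2}\varphi^\lambda\|\le\|\mathsf E^{-3/2}\mathsf w\|\le\|f^0\|\prec\kappa_l.\tag{B.12}$$
Finally, the identity $\frac1{a(a+\lambda)}=\frac2\pi\int_0^\infty\frac{\lambda\,dt}{(t^2+\lambda^2)(t^2+a^2)}$ yields
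$$v_l\mathsf m_l(\lambda)=\frac1\pi\int_0^\infty\frac\lambda{t^2+\lambda^2}\Big(1-\frac1{\epsilon_l(t)}\Big)dt.\tag{B.13}$$
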